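\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Big tiles from free subgroups and small supports]{Big tiles in groups with free subgroups and in micro-supported groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a group $\Gamma$ has a non-abelian free subgroup, then every finite $K\subset\Gamma$ lies in a tile of cardinality at most $(1+o(1))|K|^2$. This bound is asymptotically sharp, and it also holds in free Burnside groups of large odd exponent. We further prove that every finite set lies in a tile whenever $\Gamma$ has a faithful micro-supported action. This covers Thompson's group $F$ and the simple amenable groups of Juschenko and Monod.
\end{abstract}

\maketitle

Let $\Gamma$ be a group. We call a finite set $T\subset\Gamma$ a {\em tile} if $\Gamma=\bigsqcup_{c\in C}cT$ for some $C\subset\Gamma$; such a $C$ is a {\em center set} for $T$. We are concerned with the following property, also known as monotileability, which goes back to Chou \cite{Ch} and Ornstein--Weiss \cite{OW}.

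\medskip

$(P)$ : Each finite subset of $\Gamma$ is contained in some tile.

\medskip

Even when such a tile exists, it may have to be much larger than the given set.

\medskip

{\bf Example 1.} Let $m-1$ be a prime power and let $Z$ be cyclic of order $m^2-m+1$. By Singer's theorem \cite{Si}, there is $K\subset Z$ with $|K|=m$ and $KK^{-1}=Z$. Let $H$ be any group, and let $T\supset K$ be a tile of $H\times Z$ with center set $C$. If $c^{-1}c'\in Z$, then $cK$ meets $c'K$, so each coset of $Z$ contains at most one center. Hence, for each $t\in T$, at most one element of $Z$ belongs to $Ct$. It follows that $|T|\geq m^2-m+1$.

\medskip

Here are the main known results on $(P)$.

\medskip

(i) The property passes to extensions and directed unions. It holds for elementary amenable groups and for residually finite groups \cite{Ch}.

\medskip

(ii) It holds for free products of non-trivial countable groups \cite{GJS}.

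\medskip

(iii) It holds for word hyperbolic groups (Akhmedov \cite{A}).

\medskip

(iv) It holds for acylindrically hyperbolic groups, one-relator groups and two-dimensional Artin groups (MacManus--Mineh \cite{MM}).

\medskip

Seward \cite{Se} proved a version of $(P)$ for all countable groups in which several tiles of equal size are allowed. Nested sequences of tiles are studied in \cite{GJS} and \cite{CMR}. Whether every group has $(P)$ is an open question.

\medskip

The proofs of (iii) and (iv) rest on the geometry of a hyperbolic Cayley graph. We show that this geometry can be dispensed with: one free subgroup suffices, however it sits in $\Gamma$. By a different method we also treat a large class that includes non-elementary amenable groups. Two definitions are needed.

\medskip

A {\em square} is a word $ww$ with $w$ non-empty. Call a set $Y\subset\Gamma$ {\em nearly free} if every non-empty reduced word in the alphabet $Y^{\pm1}$ that represents the identity has length greater than $8$ and contains a square as a subword.

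\medskip

{\bf Example 2.} A non-abelian free group contains a free subgroup of infinite rank, and a basis of that subgroup is an infinite nearly free set.

\medskip

{\bf Example 3.} There is $N_0\geq665$, independent of the rank, such that for odd $N\geq N_0$ every non-empty reduced word that is trivial in a free Burnside group of exponent $N$ contains a ninth power (\cite[Statement 1]{AL}; see also the introduction of \cite{Co}). So the basis of $\mathbf B(\infty,N)$ is nearly free. Since $\mathbf B(\infty,N)$ embeds in $\mathbf B(2,N)$ for odd $N\geq665$ \cite{Sh}, the group $\mathbf B(2,N)$ contains an infinite nearly free set for all odd $N\geq N_0$.

\medskip

Next, let $\Gamma$ act faithfully by homeomorphisms on a non-empty Hausdorff space $\Omega$. For an open set $U$, let $\Gamma_U$ be the subgroup of elements fixing $\Omega\setminus U$ pointwise. The action is {\em micro-supported} if $\Gamma_U\neq\{1\}$ for every non-empty open $U$.

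\bigskip

Our main results are the following.

\medskip

{\bf Proposition 1.} {\em For every $\varepsilon>0$ there is $m_0$ with the following property. Let $\Gamma$ be a group containing an infinite nearly free set, for instance a group with a non-abelian free subgroup. Then every finite $K\subset\Gamma$ with $|K|\geq m_0$ is contained in a tile of cardinality at most $(1+\varepsilon)|K|^2$. In particular, $\Gamma$ has property $(P)$.}

\medskip

{\bf Proposition 2.} {\em Every group with a faithful micro-supported action on a Hausdorff space has property $(P)$.}

\medskip

Taking $H$ free of rank two in Example 1, we see that the bound in Proposition 1 is asymptotically sharp, already among word hyperbolic groups. For the groups in (iii) and (iv) that are acylindrically hyperbolic and have no non-trivial finite normal subgroup, \cite{A} and \cite{MM} give the smaller tile $K\cup\{\xi\}$. Example 1 shows that this is impossible in our generality.

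\medskip

From \cite{A} we borrow the idea of enlarging $K$ by far-away elements and then covering the points of $\Gamma$ in a suitable order, each by a far-away element of a new translate. We use about $|K|^2$ such elements, and we choose the translates with the help of four combinatorial theorems.

\medskip

{\bf Proposition 3.} a) (Hall \cite{H}) Let $(A_i)_{i\in I}$ be finite sets and $d\geq1$ an integer. If $|\bigcup_{i\in I'}A_i|\geq d|I'|$ for all finite $I'\subset I$, then the $A_i$ have pairwise disjoint subsets of cardinality $d$.

b) (Lov\'asz Local Lemma \cite{AS}) Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others. If $ep(d+1)\leq1$, then with positive probability none of them occurs.

c) (Gavinsky--Lovett--Saks--Srinivasan \cite{GLSS}) Let $S$ be a finite sum of $\{0,1\}$-valued functions of independent random variables, where each variable is used by at most $k$ of the functions. If $\mu=\mathbb E S$ and $0<\delta<1$, then $\Pr[S\leq(1-\delta)\mu]\leq\exp(-\delta^2\mu/2k)$.

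d) (Loh--Sudakov \cite[Theorem 1.1]{LS}) For every $\delta>0$ there is $\gamma>0$ such that the following holds. Let a finite graph of maximum degree at most $\Delta$ have its vertices partitioned into parts of size at least $(1+\delta)\Delta$. If no vertex has more than $\gamma\Delta$ neighbors in one part, then some independent set contains exactly one vertex from each part. \ $\square$

\medskip

We first show that nearly free sets expand almost without loss. The counting is Rosenfeld's argument \cite{R} for the list version of Thue's theorem \cite{GPZ}. A related hypothesis on power-free words is used in \cite{CST} to prove non-amenability.

\medskip

{\bf Lemma 1.} {\em If $Y$ is nearly free and $|Y|=n<\infty$, then $|XY|\geq(n-4)|X|$ and $|XY^{-1}|\geq(n-4)|X|$ for every finite $X\subset\Gamma$.}

\medskip

{\bf Proof.} Since $Y^{-1}$ is also nearly free, it is enough to prove the first inequality. By induction on $|X|$, it suffices to find in each non-empty finite $X$ a point $x$ such that $xy\in(X\setminus\{x\})Y$ for at most four $y\in Y$.

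Suppose there is no such point. For each $x\in X$, fix five letters $y\in Y$ and, for each of them, a letter $z(x,y)\in Y\setminus\{y\}$ with $xy\,z(x,y)^{-1}\in X$. Fix $x_0\in X$. A {\em walk} of length $t$ is a sequence
$$x_s=x_{s-1}y_sz_s^{-1},\qquad 1\leq s\leq t,$$
where $y_s$ is one of the five letters at $x_{s-1}$, $z_s=z(x_{s-1},y_s)$, and $y_s\neq z_{s-1}$ for $s\geq2$. A walk is determined by the word $y_1\cdots y_t$. Let $w_t$ be the number of walks for which this word contains no square, so that $w_0=1$.

We claim that $w_{t+1}\geq2w_t$ for all $t$. Every square-free walk of length $t$ has at least four extensions by one step. If an extension is not square-free, then its word ends in a square $vv$, so the extension is determined by $\ell=|v|$ and by its first $t+1-\ell$ steps. By induction,
$$w_{t+1}\geq4w_t-(w_t+w_{t-1}+\dots+w_0)\geq2w_t.$$

Thus there is a square-free walk of length $|X|$. It visits some point twice, which gives a relation $y_az_a^{-1}\cdots y_bz_b^{-1}=1$ with $a\leq b$. This word is reduced, so it contains a square $vv$. As the exponents alternate, $|v|$ is even, and the positive letters of $vv$ form a square in $y_a\cdots y_b$. This is a contradiction. \ $\square$

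\medskip

The next lemma puts such a set in general position with respect to $K$.

\medskip

{\bf Lemma 2.} {\em Suppose that $\Gamma$ contains an infinite nearly free set. Let $K\subset\Gamma$ be finite and non-empty, and let $n\geq5$. Then there is $R\subset\Gamma\setminus K$ with $|R|=n$ such that

a) $|XR|\geq(n-4)|X|$ and $|XR^{-1}|\geq(n-4)|X|$ for all finite $X\subset\Gamma$;

b) for each fixed $i\in\{1,2,3,4\}$, the sets $\Sigma_i(r)$, $r\in R$, are pairwise disjoint, where}
\begin{align*}
\Sigma_1(r)&=r^{-1}KK^{-1}, & \Sigma_3(r)&=r^{-1}(R\setminus\{r\})K^{-1},\\
\Sigma_2(r)&=r^{-1}KR^{-1}, & \Sigma_4(r)&=\{r^{-1}r_1r_2^{-1}: r_1,r_2\in R,\ r\neq r_1\neq r_2\}.
\end{align*}

{\bf Proof.} Let $\mathcal Y$ be infinite and nearly free. Distinct reduced words in $\mathcal Y^{\pm1}$ of length at most $4$ represent distinct elements. So, after discarding finitely many letters, we may assume that no reduced word of length $4$ represents an element of $K^{-1}K$. Choose $Y\subset\mathcal Y$ with $|Y|=n$. For the same reason, all but finitely many $u\in\mathcal Y\setminus Y$ satisfy $uY\cap K=\emptyset$ and
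\begin{equation}\label{generic}
uy'y^{-1}u^{-1}\notin KK^{-1}KK^{-1}\cup KY^{-1}YK^{-1}\quad\text{for all distinct }y,y'\in Y.
\end{equation}
Fix such a $u$ and put $R=uY$. Then a) follows from Lemma 1.

For b), let $r=uy$ and $r'=uy'$ be distinct elements of $R$, and suppose that $\Sigma_i(r)$ meets $\Sigma_i(r')$. If $i=1$, then $r'r^{-1}\in KK^{-1}KK^{-1}$. If $i=2$, then $r'r^{-1}\in KR^{-1}RK^{-1}=KY^{-1}YK^{-1}$. Both contradict \eqref{generic}.

If $i=3$, then $y^{-1}y_1k^{-1}=y'^{-1}y_1'k'^{-1}$ with $k,k'\in K$, $y_1\neq y$ and $y_1'\neq y'$. So the reduced word $y_1'^{-1}y'y^{-1}y_1$ represents an element of $K^{-1}K$, which we have excluded.

If $i=4$, then cancelling $u$ gives an equality $y^{-1}y_1y_2^{-1}=y'^{-1}y_1'y_2'^{-1}$ between two distinct reduced words of length $3$, which is impossible. \ $\square$

\bigskip

{\bf Proof of Proposition 1.} The last assertion follows from the first, since $\Gamma$ is infinite and $K$ may be enlarged. Fix $0<\delta<1/11$ with $8\delta\leq\varepsilon$, and let $m=|K|$. Throughout, $m$ is assumed to be large in terms of $\delta$ alone. Let $n=\lceil(1+7\delta)m^2\rceil$, take $R$ from Lemma 2, and put
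$$T=K\sqcup R.$$
Then $|T|\leq(1+8\delta)m^2\leq2m^2$. We show that $T$ is a tile.

For a finite set $X\subset\Gamma$, consider the sets $C\subset\Gamma$ such that every $x\in X$ lies in $cT$ for exactly one $c\in C$. They form a closed subset of $\{0,1\}^\Gamma$, which shrinks as $X$ grows. By compactness, it suffices to cover a given finite $X$ by pairwise disjoint translates of $T$.

\medskip

{\em Candidates and their conflicts.} By Lemma 2a) and Proposition 3a), there are pairwise disjoint sets $V_x\subset xR^{-1}$, $x\in\Gamma$, and pairwise disjoint sets $W_c\subset cR$, $c\in\Gamma$, all of cardinality $n-4$. We call the elements of $V_x$ the {\em candidates} for $x$. An element is a candidate for at most one point. For $c\in V_x$ and $y\in\Gamma$, put
$$D(c)=cT\setminus\{x\},\qquad L(c)=cR\setminus(W_c\cup\{x\}),\qquad Q(y)=yR^{-1}\setminus V_y.$$
Then $|L(c)|\leq4$ and $|Q(y)|=4$. If $y\in D(c)$, then $y\neq x$, so $c\notin V_y$. Hence
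\begin{equation}\label{few}
y\in D(c)\quad\Longrightarrow\quad c\in yK^{-1}\cup Q(y).
\end{equation}
For a candidate $c$, define $N_1(c)=cKK^{-1}\setminus\{c\}$ and
$$N_2(c)=\Big(\bigcup_{y\in cK}Q(y)\ \cup\bigcup_{y\in L(c)}\big(yK^{-1}\cup Q(y)\big)\Big)\setminus\{c\}.$$
We have $|N_1(c)|\leq m^2$ and $|N_2(c)|\leq8m+16\leq9m$.

Suppose that $c,c'$ are distinct candidates and $y\in D(c)\cap D(c')$. The point $y$ lies in at most one of $W_c$ and $W_{c'}$, say $y\notin W_c$. Then $y\in cK\cup L(c)$, and \eqref{few} applied to $c'$ gives $c'\in N_1(c)\cup N_2(c)$. Thus, for distinct candidates $c,c'$,
\begin{equation}\label{conflict}
\begin{gathered}
D(c)\cap D(c')\neq\emptyset\quad\Longrightarrow\\
c'\in N_1(c)\cup N_2(c)\ \text{ or }\ c\in N_1(c')\cup N_2(c').
\end{gathered}
\end{equation}

Now let $c=xr^{-1}\in V_x$. Then $\{c\}\cup N_1(c)=x\Sigma_1(r)$, and $Q(y)\subset x\Sigma_2(r)$ for $y\in cK$. A point $y\in L(c)$ has the form $cr_1$ with $r_1\in R\setminus\{r\}$, so $yK^{-1}\subset x\Sigma_3(r)$ and $Q(y)\setminus\{c\}\subset x\Sigma_4(r)$. Therefore
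\begin{equation}\label{window}
\{c\}\cup N_1(c)\cup N_2(c)\ \subset\ x\bigcup_{i=1}^4\Sigma_i(r)\ \subset\ xT^{-1}TT^{-1}.
\end{equation}

\medskip

{\em Ordering $X$.} Let $X'\subset X$ be non-empty. By \eqref{few}, at most $(m+4)|X'|$ candidates $c$ satisfy $D(c)\cap X'\neq\emptyset$. So for some $x\in X'$ at most $m+4$ of them lie in $V_x$. Start with $X'=X$, put such a point last, remove it, and repeat. This gives an enumeration $x_1,\dots,x_N$ of $X$ and sets $V_i'\subset V_{x_i}$ with $|V_i'|\geq n-m-8$, such that
\begin{equation}\label{order}
x_j\notin cT\quad\text{whenever } j<i \text{ and } c\in V_i'.
\end{equation}

\medskip

{\em Thinning the candidates.} Let $\theta=\delta/(9m)$ and $\Delta=(1+\delta)\theta m^2$. Mark the elements of the finite set $XT^{-1}TT^{-1}$ independently, each with probability $\theta$. Call $c\in\bigcup_iV_i'$ {\em good} if $c$ is marked, no element of $N_2(c)$ is marked, and at most $\Delta$ elements of $N_1(c)$ are marked.

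The second condition fails with probability at most $9m\theta=\delta$. By Chebyshev's inequality, the third fails with probability at most $1/(\delta^2\theta m^2)\leq\delta$. Both are independent of the mark at $c$, so $c$ is good with probability at least $(1-2\delta)\theta$. Let $G_i$ be the set of good elements of $V_i'$. Then
$$\mu_i:=\mathbb E|G_i|\geq(1-2\delta)\theta(n-m-8)\geq\theta m^2=\delta m/9.$$

By \eqref{window} and Lemma 2b), any one mark affects the goodness of at most four elements of $V_i'$. So, by Proposition 3c), the event $|G_i|\leq(1-\delta)\mu_i$ has probability at most $\exp(-\delta^3m/72)$. This event depends only on the marks in $x_iT^{-1}TT^{-1}$. It is therefore mutually independent of all but at most $|T|^6\leq64m^{12}$ of the other such events. As $m$ is large, Proposition 3b) provides a marking for which, for every $i$,
$$|G_i|\geq(1-3\delta)\theta(n-m-8)\geq(1+\delta)\Delta.$$
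The last inequality holds because $(1-3\delta)(1+7\delta)>(1+\delta)^2$. We fix this marking.

\medskip

{\em Placing the tiles.} Form a graph on $G_1\sqcup\dots\sqcup G_N$ by joining $c$ and $c'$ when $c'\in N_1(c)$. This relation is symmetric. Good elements are marked, so all degrees are at most $\Delta$. If $x_ir^{-1}\in G_i$ is a neighbor of $c$, then $c\in x_i\Sigma_1(r)$, and by Lemma 2b) this determines $r$. So each vertex has at most one neighbor in each $G_i$.

Since $\Delta\geq\delta m/9$ is large, Proposition 3d) gives an independent set $\{c_1,\dots,c_N\}$ with $c_i\in G_i$. For $i\neq j$ we have $c_j\notin N_1(c_i)$ by independence, and $c_j\notin N_2(c_i)$ because $c_j$ is marked and $c_i$ is good. By \eqref{conflict}, the sets $D(c_i)=c_iT\setminus\{x_i\}$ are pairwise disjoint.

Finally, for $i=1,\dots,N$ in turn, place the translate $c_iT$ if $x_i$ is not covered by the translates already placed. At the end $X$ is covered. Suppose that $c_jT$ and $c_iT$ were both placed, with $j<i$. Then $x_i\notin c_jT$ by the rule, $x_j\notin c_iT$ by \eqref{order}, and $D(c_j)\cap D(c_i)=\emptyset$. So the placed translates are pairwise disjoint. \ $\square$

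\bigskip

Groups with micro-supported actions can be amenable, so expansion is of no use for Proposition 2. Instead, we construct tiles $kB$, $k\in K$, that share one center set, and we assemble a new tile from pieces of them.

Fix a faithful micro-supported action of $\Gamma$ on $\Omega$. For an open set $U$, let $H_U$ be the subgroup fixing $U$ pointwise. The subgroups $\Gamma_U$ and $H_U$ commute and intersect trivially. The space $\Omega$ has no isolated points, so its non-empty open subsets are infinite.

\medskip

{\bf Lemma 3.} {\em a) For every non-empty open $U$ and every $m\geq1$, the group $\Gamma_U$ contains $\Z^m$, or $(\Z/p\Z)^m$ for some prime $p$.

b) Let $\Phi\subset\Gamma$ be finite and symmetric, and let $J\subset\Gamma\setminus\{1\}$ be finite. There are non-empty open sets $U_h$, $h\in J$, such that for all $f\in\Phi$ and $h,h'\in J$:}
\begin{itemize}
\item $hU_h\cap U_h=\emptyset$;
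\item $fU_h\cap U_{h'}=\emptyset$ {\em if} $h\neq h'$;
\item {\em either $f\in H_{U_h}$ or} $fU_h\cap U_h=\emptyset$.
\end{itemize}

\medskip

{\bf Proof.} a) Suppose that $V\subset U$ is non-empty and open, and that $g_1,\dots,g_d\in\Gamma_U$ have pairwise disjoint images $g_iV$. This holds for $d=1$. Choose $1\neq g\in\Gamma_V$ and a non-empty open $V'\subset V$ with $gV'\cap V'=\emptyset$. The $2d$ sets $g_iV'$ and $g_igV'$ are pairwise disjoint. Iterating, we may assume that $d\geq m$. Take $a\in\Gamma_V$ of infinite or prime order. The conjugates $g_iag_i^{-1}$, $1\leq i\leq m$, have disjoint supports and generate the required subgroup.

b) The set of points moved by $h$ is open and non-empty, hence infinite. So we can choose, one at a time, points $\omega_h$ with $h\omega_h\neq\omega_h$ and $\omega_{h'}\notin\Phi\omega_h$ for $h\neq h'$. Small neighborhoods $U_h$ of these points satisfy the first two conditions. Now consider each pair $(f,h)$ in turn. If $f\notin H_{U_h}$, replace $U_h$ by a non-empty open subset that is disjoint from its image under $f$. Conditions already obtained are preserved by shrinking. \ $\square$

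\medskip

{\bf Lemma 4.} {\em Let $2\leq m\leq q$. In a finite-dimensional vector space $V$ over the field with $q$ elements, any $m$ subspaces of the same dimension have a common complement.}

\medskip

{\bf Proof.} We use induction on the codimension, the case of codimension zero being trivial. If the subspaces are proper, their union has at most $m(|V|/q-1)+1<|V|$ elements. Pick $v$ outside the union, add $v$ to each subspace, and take a common complement $M$ of the enlarged subspaces. Then $M+\langle v\rangle$ is a common complement of the original ones. \ $\square$

\bigskip

{\bf Proof of Proposition 2.} Let $K\subset\Gamma$ be finite. We may assume that $1\in K$ and $m=|K|\geq2$. Put $E=KK^{-1}K$ and $J=K^{-1}K\setminus\{1\}$. Let $U_h$, $h\in J$, be given by Lemma 3b) with $\Phi=E^{-1}E$.

By Lemma 3a), choose $A_h\leq\Gamma_{U_h}$ isomorphic to $\Z^m$ or to $(\Z/p_h\Z)^m$ with $p_h$ prime. In the first case put $p_h=2$. Let $\bar A_h$ be the quotient of $A_h$ by its subgroup of $p_h$-th powers. We identify $\bar A_h$ with the additive group of a field with $p_h^m\geq m$ elements, and denote the quotient maps by a bar.

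\medskip

{\em A finite lamp group.} Call a set $s=eU_h$ with $e\in E$ a {\em site of type $h$}. Two sites $eU_h$ and $e'U_{h'}$ are disjoint unless $h=h'$ and $e^{-1}e'\in H_{U_h}$. In the latter case they are equal, and conjugation by $e$ and by $e'$ agree on $A_h$. So each site $s=eU_h$ carries a well-defined copy $A_s=eA_he^{-1}$ of $A_h$, with a well-defined identification with $A_h$. Put
$$S_0=\{U_h:h\in J\},\qquad S_1=KS_0,\qquad S_2=K^{-1}S_1,\qquad S_3=KS_2.$$
Then $S_0\subset S_1\subset S_2\subset S_3$, and $S_3$ is the finite set of all sites. Each $k\in K$ maps $S_2$ injectively into $S_3$, preserving types, and $kS_2\supset S_1$. Moreover, for $s\in S_2$, conjugation by $k$ maps $A_s$ onto $A_{ks}$ and respects the identifications.

Since distinct sites are disjoint, the groups $A_s$ generate their direct product $L=\prod_{s\in S_3}A_s\leq\Gamma$. We write $\lambda_s$ for the components of $\lambda\in L$. Let $\bar L=\bigoplus_{s\in S_3}\bar A_s$, and for $S\subset S_3$ let $\bar L(S)=\bigoplus_{s\in S}\bar A_s$.

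\medskip

{\em A common center set.} Fix a type $h$. The summands of type $h$ in $\bar L(S_3\setminus S_1)$ form a vector space over the field $\bar A_h$. For each $k\in K$, those indexed by $kS_2\setminus S_1$ span a subspace, whose dimension does not depend on $k$. Apply Lemma 4 to each type and take the direct sum. We obtain a subgroup $\bar M\leq\bar L(S_3\setminus S_1)$ such that
$$\bar L=\bar M\oplus\bar L(kS_2)\quad\text{for all }k\in K.$$
Let $M\leq L$ be the preimage of $\bar M$.

For each $h$, choose a set $B_h\subset A_h$ that contains $1$ and maps bijectively onto $\bar A_h$. Let $B_s\subset A_s$ be its copies, and put $B=\prod_{s\in S_2}B_s$. This is a finite set containing $1$. The set $kBk^{-1}$ maps bijectively onto $\bar L(kS_2)$, so it is a transversal for $M$ in $L$.

Let $\Theta$ be any set of representatives of the left cosets of $L$ in $\Gamma$, and put $C=\Theta M$. Then $\Gamma=\bigsqcup_{c\in C}ckBk^{-1}$. Multiplying on the right by $k$, we get
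\begin{equation}\label{common}
\Gamma=\bigsqcup_{c\in C}ckB\quad\text{for every }k\in K.
\end{equation}

\medskip

{\em Separating the sets $Ck$.} The subgroup $A_hH_{U_h}$ is the direct product of $A_h$ and $H_{U_h}$. Choosing a representative in each of its left cosets, we obtain a function $\xi_h:\Gamma\to\bar A_h$ with
$$\xi_h(ga\eta)=\xi_h(g)+\bar a\qquad(g\in\Gamma,\ a\in A_h,\ \eta\in H_{U_h}).$$
Let $k\in K$ and $s=kU_h\in S_1$. The value $\xi_h(gk)$ depends only on $g$ and $s$, because $kU_h=k'U_h$ implies $k^{-1}k'\in H_{U_h}$. For $\lambda\in L$, the element $\lambda_s^{-1}\lambda$ fixes $s$ pointwise. Hence $k^{-1}\lambda k$ is the product of $k^{-1}\lambda_sk\in A_h$ and an element of $H_{U_h}$, and so
\begin{equation}\label{equiv}
\xi_h(g\lambda k)=\xi_h(gk)+\bar\lambda_{kU_h}\qquad(g\in\Gamma,\ \lambda\in L,\ k\in K).
\end{equation}

There are at most $m$ sites of type $h$ in $S_1$. Assign to them distinct labels $\iota(s)\in\bar A_h$. By \eqref{equiv}, each left coset of $L$ contains an element $g$ with $\xi_h(gk)=\iota(kU_h)$ for all $h\in J$ and $k\in K$. We take $\Theta$ to consist of such elements. As $\bar M$ vanishes on $S_1$, the same equalities then hold for every $g\in C$.

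Let $\bar A=\bigoplus_{h\in J}\bar A_h$ and $\xi=(\xi_h)_h:\Gamma\to\bar A$. Put $v_k=(\iota(kU_h))_h$ for $k\in K$, and $\beta(b)=(\bar b_{U_h})_h$ for $b\in B$. We have just seen that $\xi(ck)=v_k$ for $c\in C$. Applying \eqref{equiv} with $ck$, $b$, $1$ in place of $g$, $\lambda$, $k$, we obtain
\begin{equation}\label{colour}
\xi(ckb)=v_k+\beta(b)\qquad(c\in C,\ k\in K,\ b\in B).
\end{equation}
The vectors $v_k$ are pairwise distinct. Indeed, if $k\neq k'$ and $h=k^{-1}k'$, then $k'U_h=khU_h$ is disjoint from $kU_h$, so these two sites have different labels.

\medskip

{\em The tile.} Choose a map $\kappa:\bar A\to K$ with $\kappa(v_k)=k$ for all $k\in K$, and set
$$T_k=\{kb:\ b\in B,\ \kappa(v_k+\beta(b))=k\}.$$
Taking $b=1$ shows that $k\in T_k$. By \eqref{common} and \eqref{colour},
$$\{g\in\Gamma:\kappa(\xi(g))=k\}=\bigsqcup_{c\in C}cT_k.$$
As $k$ ranges over $K$, the sets on the left partition $\Gamma$. Therefore $T=\bigsqcup_{k\in K}T_k$ is a tile with center set $C$, and it contains $K$. \ $\square$

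\bigskip

We record some consequences. To our knowledge, each item contains groups for which $(P)$ was not known.

\medskip

{\bf Proposition 4.} {\em The following groups have property $(P)$:

a) every group in which each finitely generated subgroup is elementary amenable or contains a non-abelian free subgroup;

b) every Artin group;

c) every group containing $\mathbf B(2,N)$ with $N\geq N_0$ odd, in particular every free Burnside group of such exponent and of rank at least two;

d) Thompson's group $F$;

e) the topological full group of a minimal homeomorphism of the Cantor set, and its commutator subgroup.}

\medskip

{\bf Proof.} In a), apply Proposition 1 if the group has a non-abelian free subgroup, and (i) otherwise. A non-abelian Artin group has two non-commuting standard generators, and their squares generate a free group of rank two \cite{CP}. So b) follows from a). Item c) follows from Example 3 and Proposition 1.

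The action of $F$ on $(0,1)$ is faithful and micro-supported, which gives d). For e), let $\varphi$ be the homeomorphism. By minimality, every non-empty open set contains three disjoint non-empty clopen sets $V$, $\varphi^iV$, $\varphi^jV$. The full group contains a copy of the symmetric group permuting these three sets, and its $3$-cycles are commutators. So both groups act in a micro-supported way, and Proposition 2 applies. \ $\square$

\bigskip

Acylindrically hyperbolic groups contain non-abelian free subgroups, so Proposition 1 recovers property $(P)$ for the groups of \cite{A} and the acylindrically hyperbolic groups of \cite{MM}. Item b) was obtained in \cite{MM} conditionally on the conjectured acylindrical hyperbolicity of the central quotients of irreducible Artin groups. For minimal subshifts, the commutator subgroups in e) are infinite, finitely generated, simple and amenable \cite{Ma, JM}.

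We have not settled the general question, either for all amenable groups or for all non-amenable groups. A group without $(P)$, if there is one, contains no infinite nearly free set and has no faithful micro-supported action. We also do not claim that the tiles of Proposition 2 are F{\o}lner sets when $\Gamma$ is amenable, so Weiss's question on F{\o}lner tiles \cite{W} remains open.

\begin{thebibliography}{GLSS}

\bibitem[AL]{AL} S. I. Adian, I. G. Lysenok, The method of classification of periodic words and the Burnside problem, Contemp. Math. 131, Part 1 (1992), 13--28.

\bibitem[A]{A} A. Akhmedov, Big tiles in hyperbolic groups, arXiv:2309.02607.

\bibitem[AS]{AS} N. Alon, J. Spencer, {\em The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem[CST]{CST} A. Cascioli, S. Shepherd, K. Tent, A new proof of nonamenability for free Burnside groups of odd exponent, arXiv:2611.16826.

\bibitem[CMR]{CMR} P. Cecchi Bernales, E. Molina, C. Rivas, Extensions of congruent monotileable (and amenable) groups, arXiv:2611.34879.

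\bibitem[Ch]{Ch} C. Chou, Elementary amenable groups, Illinois J. Math. 24 (1980), 396--407.

\bibitem[Co]{Co} R. Coulon, A criterion for detecting trivial elements of Burnside groups, arXiv:1211.4267.

\bibitem[CP]{CP} J. Crisp, L. Paris, The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group, Invent. Math. 145 (2001), 19--36.

\bibitem[GJS]{GJS} S. Gao, S. Jackson, B. Seward, Group colorings and Bernoulli subflows, Mem. Amer. Math. Soc. 241 (2016).

\bibitem[GLSS]{GLSS} D. Gavinsky, S. Lovett, M. Saks, S. Srinivasan, A tail bound for read-$k$ families of functions, Random Structures Algorithms 47 (2015), 99--108.

\bibitem[GPZ]{GPZ} J. Grytczuk, J. Przyby{\l}o, X. Zhu, Nonrepetitive list colourings of paths, Random Structures Algorithms 38 (2011), 162--173.

\bibitem[H]{H} M. Hall, Distinct representatives of subsets, Bull. Amer. Math. Soc. 54 (1948), 922--926.

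\bibitem[JM]{JM} K. Juschenko, N. Monod, Cantor systems, piecewise translations and simple amenable groups, Ann. of Math. 178 (2013), 775--787.

\bibitem[LS]{LS} P.-S. Loh, B. Sudakov, Independent transversals in locally sparse graphs, J. Combin. Theory Ser. B 97 (2007), 904--918.

\bibitem[MM]{MM} J. MacManus, L. Mineh, Tiling in some nonpositively curved groups, arXiv:2401.09545.

\bibitem[Ma]{Ma} H. Matui, Some remarks on topological full groups of Cantor minimal systems, Internat. J. Math. 17 (2006), 231--251.

\bibitem[OW]{OW} D. Ornstein, B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, J. Analyse Math. 48 (1987), 1--141.

\bibitem[R]{R} M. Rosenfeld, Another approach to non-repetitive colorings of graphs of bounded degree, Electron. J. Combin. 27 (2020), Paper 3.43.

\bibitem[Se]{Se} B. Seward, Burnside's Problem, spanning trees and tilings, Geom. Topol. 18 (2014), 179--210.

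\bibitem[Sh]{Sh} V. L. Shirvanyan, Embedding the group $\mathbf B(\infty,n)$ in the group $\mathbf B(2,n)$, Math. USSR-Izv. 10 (1976), 181--199.

\bibitem[Si]{Si} J. Singer, A theorem in finite projective geometry and some applications to number theory, Trans. Amer. Math. Soc. 43 (1938), 377--385.

\bibitem[W]{W} B. Weiss, Monotileable amenable groups, Amer. Math. Soc. Transl. Ser. 2, 202 (2001), 257--262.

\end{thebibliography}

\end{document}
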